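\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem*{reftheorem}{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem*{ML}{Main Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{introcor}{Corollary}
\newtheorem{prop}{Proposition}

\numberwithin{equation}{section}
\newcommand{\emb}{\hookrightarrow}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Nearly volume-filling symplectic embeddings of polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ and $P'$ be polydisks whose factors have areas $a_1 \le \dots \le a_n$ and $b_1 \le \dots \le b_n$. Guth proved that $P$ symplectically embeds in $P'$ if the ratios $b_1/a_1$ and $\operatorname{vol} P'/\operatorname{vol} P$ both exceed a constant depending on $n$. We show that any volume ratio larger than $1$ is enough, once $b_1/a_1$ is large. We can even take $b_1 = 2a_1$, the smallest possible value, if $b_2/a_1$ is large. With a larger volume ratio, we reduce the required value of $b_1/a_1$ from exponential in $n$ to $12n$. Finally, we show that in dimension four some volume must be lost when $b_1 = 2a_1$, and we compute how much.
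\end{abstract}

\maketitle

\section{Introduction}

This paper is about the constants in Guth's embedding theorem for polydisks \cite{Gu}. That theorem says that conservation of volume and Gromov's non-squeezing theorem \cite{Gr} decide, up to dimensional constants, whether one polydisk fits in another. We show that the volume condition is asymptotically exact, and we improve the dependence on the dimension.

We measure disks by area, so constants for radii are the square roots of ours. Let $D(a)$ be the open disk of area $a$, and let $P(a_1, \dots, a_n) = D(a_1) \times \dots \times D(a_n)$ with the standard symplectic form. Throughout, $n \ge 2$, and $P = P(a_1, \dots, a_n)$ and $P' = P(b_1, \dots, b_n)$ have $a_1 \le \dots \le a_n$ and $b_1 \le \dots \le b_n$. We write $X \emb Y$ if every relatively compact open subset of $X$ symplectically embeds in $Y$. This relation is transitive and is preserved by products. If it holds for a slightly enlarged copy of $P$, then $P$ itself embeds.

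If $P \emb P'$, then $a_1 \le b_1$ and $a_1 \cdots a_n \le b_1 \cdots b_n$. Here is Guth's converse.

\begin{reftheorem}[Guth]
There is a constant $C(n)$ such that $P$ symplectically embeds in $P'$ whenever $C(n)\, a_1 \le b_1$ and $C(n)\, a_1 \cdots a_n \le b_1 \cdots b_n$.
\end{reftheorem}

To state our main result, we define for $0 < \epsilon < 1$
$$K(n,\epsilon) = (8n/\epsilon)^3 \cdot \min \big\{ 2^n, \ (8n/\epsilon)^{\log_2 n} \big\}.$$

\begin{introtheorem}\label{t1}
Suppose that $b_1 \ge 2a_1$ and $b_2 \ge K(n,\epsilon)\, a_1$. If
$$a_1 a_2 \cdots a_n \le (1-\epsilon) \, a_1 \lfloor b_1/a_1 \rfloor \, b_2 \cdots b_n,$$
then $P \emb P'$.
\end{introtheorem}

When $b_1/a_1$ is an integer, the last hypothesis reads $\operatorname{vol} P \le (1-\epsilon) \operatorname{vol} P'$. Nothing is assumed about the ratios between $a_2, \dots, a_n$. For $n \ge 3$, the number $2$ cannot be lowered, whatever the values of $K$ and $\epsilon$. Indeed, Hind and Kerman \cite[Theorem 1.5]{HK} proved that if $b_1 < 2a_1$ and $b_2$ is fixed, then $P(a_1, S, \dots, S)$ does not embed in $P(b_1,b_2) \times \RR^{2n-4}$ for large $S$.

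When $b_1/a_1$ is large the rounding is negligible, and we get Guth's theorem with a volume constant arbitrarily close to $1$.

\begin{introcor}\label{c1}
If $K(n,\epsilon/2)\, a_1 \le b_1$ and $a_1 \cdots a_n \le (1-\epsilon)\, b_1 \cdots b_n$, then $P \emb P'$.
\end{introcor}

The target does not have to be a polydisk.

\begin{introcor}\label{c2}
Let $M$ be a connected symplectic manifold of dimension $2n$ and finite volume, and let $0 < \epsilon < 1$. There is a $\delta > 0$ such that every polydisk $P$ with $a_1 \le \delta$ and $\operatorname{vol} P \le (1-\epsilon) \operatorname{vol} M$ symplectically embeds in $M$.
\end{introcor}

Guth does not estimate $C(n)$. His proof repeats one step about $n$ times, enlarging the smallest factor by a fixed ratio each time, so the constant it gives is at least exponential in $n$. Corollary \ref{c1} gives $C(n) = n^{O(\log n)}$. If we are willing to waste volume, the first constant becomes linear.

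\begin{introtheorem}\label{t2}
If $12n \, a_1 \le b_1$ and $4 \cdot 288^{n-2}\, a_1 \cdots a_n \le b_1 \cdots b_n$, then $P \emb P'$. In particular, if $a_1 \le b_1$ and $a_1 \cdots a_n \le b_1 \cdots b_n$, then
$$P \emb P(12n\, b_1, \dots, 12n\, b_n).$$
\end{introtheorem}

So whenever the two classical obstructions vanish, it is enough to multiply the radii of $P'$ by $\sqrt{12n}$.

\vskip5pt

{\bf How far can one go?}

\vskip5pt

The cleanest conceivable statement is that $P \emb P'$ whenever $2a_1 \le b_1$ and $\operatorname{vol} P \le \operatorname{vol} P'$. This is false.

\begin{introtheorem}\label{t3}
Let $a \ge 1$ and $b \ge 2$. Then $P(1,a) \emb P(2,b)$ if and only if $a \le 2b-2$.
\end{introtheorem}

The volume would allow $a = 2b$. So for $n=2$ we cannot take $\epsilon = 0$ in Theorem~\ref{t1}, no matter how large $b_2/a_1$ is.

We leave three questions open. We do not know whether $\epsilon = 0$ is possible when $n \ge 3$ or when $b_1/a_1$ is large. We do not know whether the rounding in Theorem \ref{t1} is needed. Finally, we do not know whether $12n$ in Theorem \ref{t2} can be replaced by an absolute constant. The best lower bound known to us is the $2$ of Hind and Kerman.

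\vskip5pt

{\bf Earlier work}

\vskip5pt

Guth's theorem for $n=2$ goes back to Traynor \cite{T}. Schlenk \cite{S} developed the folding construction of Lalonde and McDuff \cite{LM} and used it to prove that rescaled copies of $P(1, \dots, 1, a)$ asymptotically fill any connected symplectic manifold of finite volume as $a \to \infty$. Corollary \ref{c2} extends this from polydisks with one long factor to all polydisks with one short factor. The new cases include those where $a_1 \cdots a_k$ is much larger than $b_1 \cdots b_k$ for some $1<k<n$, which is the phenomenon Guth discovered.

Most later work on Guth's construction concerns targets of infinite volume. Hind and Kerman \cite{HK} showed that $2$ is the exact threshold for embedding $P(1,S,\dots,S)$ in $P(b,b) \times \RR^{2n-4}$ for all $S$. Pelayo and V\~u Ng\d{o}c \cite{PV} treated $S = \infty$, Hind \cite{H} recast the construction as a kind of folding, and Irvine \cite{I} studied the stabilized problem for two polydisks. In finite volume, Buse and Hind \cite{BH} found volume-filling embeddings of thin ellipsoids, and ball packings of a ball in dimension at least six were recently determined in \cite{O}. Those results do not cover polydisk domains. As far as we know, the constants in Guth's theorem for general $P$ and $P'$ have not been improved before.

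The embedding in Theorem \ref{t3} is ordinary folding. The obstruction is a short application of a criterion of Hutchings \cite{Hu}. The sharp results of this kind that we know of, in \cite{Hu} and \cite{I}, concern the range where folding does not help.

\vskip5pt

{\bf Outline}

\vskip5pt

Let $\Sigma(A)$ be a torus of area $A$ with one point removed. As in \cite{Gu}, our embeddings pass through products of such surfaces. We need a way to place these surfaces in a polydisk while losing very little volume.

\begin{ML}
Let $c>0$, and let $m \ge 2$ be an integer.
\begin{enumerate}
\item[(a)] If $b > c$, then $D(c) \times D\big(m(b-c)\big) \emb D(mc) \times D(b)$.
\item[(b)] If $b > 2c$, then $D(c) \times \Sigma\big(m(b-2c)\big) \emb D(mc) \times D(b)$.
\end{enumerate}
\end{ML}

Section 2 contains the proof. In Section 3, we apply part (b) along a binary tree and combine it with a volume-efficient form of the Polterovich--Guth embedding. This gives Theorems \ref{t1} and \ref{t2} and the corollaries. Theorem \ref{t3} is proved in an appendix.

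\section{The main lemma}

Part (a) of the main lemma is a variant of multiple folding and wrapping \cite{S,T}. Part (b) builds on \cite[Lemma 3.1]{Gu} and on its sharp form in \cite[Section 4]{HK}. Those constructions immerse a punctured torus in the plane and separate two crossing strips by lifting one of them in the other factor. We use an $m$-sheeted covering instead, so that nearly every point of the target is used. The fraction of the volume that we lose is $c/b$ in part (a) and $2c/b$ in part (b).

Here is how we will use part (b). Reading it from right to left, it trades two disks for one smaller disk and one punctured torus. Two of these smaller disks can then be traded in the same way, and so on. Starting from $n-1$ disks, we end with one disk and $n-2$ punctured tori. Working in parallel, this takes about $\log_2 n$ rounds.

We use the following consequence of Moser's theorem \cite{M}, in its version for manifolds with boundary \cite{B}. Let $S$ be the interior of a compact connected surface with boundary, with an area form of total area $A$. Then $D(A) \emb S$, and if $S$ has positive genus, then $\Sigma(A) \emb S$. Indeed, after cutting $S$ along arcs, we find in it a closed disk of any area less than $A$. If the genus is positive, we also find a one-holed torus of any such area. We will identify open rectangles with disks of the same area.

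\begin{proof}[Proof of the main lemma]
By scaling we may take $c=1$. Let $g=1$ in part (a) and $g=2$ in part (b), so that $b>g$. Fix a small $\delta>0$, and let $\sigma$ be the area form of $D(b)$.

\vskip3pt
{\it Step 1: a family of planar domains.} We choose compact domains $\Omega_s \subset D(b)$ with smooth boundary, depending smoothly on $s \in [0,1]$. Each $\Omega_s$ is a fixed closed disk of area $b-\delta$ with $2g$ holes. Half of the holes have area $\delta+s$, and the other half have area $\delta+1-s$. To arrange this, take $g$ disjoint regions in the fixed disk, each identified with a rectangle of area $1+3\delta$. In each one place two holes side by side, shaped like rectangles with rounded corners, and let one widen as the other narrows.

The area of $\Omega_s$ is $b-g-(2g+1)\delta$, which does not depend on $s$. By Moser's argument with parameters, there is a smooth family of area-preserving diffeomorphisms $\phi_s : \Omega_0 \to \Omega_s$. Put $\Phi(s,z) = \phi_s(z)$. Then
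\begin{equation}\label{pull}
\Phi^* \sigma = \sigma + ds \wedge \alpha_s,
\end{equation}
where $\alpha_s$ is the $1$-form on $\Omega_0$ given by $\alpha_s(v) = \sigma(\partial_s \phi_s, d\phi_s(v))$. Since $\Phi^*\sigma$ is closed, each $\alpha_s$ is closed. The integral of $\alpha_s$ counterclockwise around a hole is the derivative of the area of that hole, which is $+1$ or $-1$. These loops generate $H_1(\Omega_0)$. Hence the class of $\alpha_s$ is integral and independent of $s$.

\vskip3pt
{\it Step 2: a covering surface.} Reducing the periods of $\alpha_s$ modulo $m$ gives a surjection $\pi_1(\Omega_0) \to \ZZ/m\ZZ$. Let $\pi: S \to \operatorname{int} \Omega_0$ be the corresponding connected $m$-sheeted covering, with area form $\pi^*\sigma$. Its area is $m(b-g-(2g+1)\delta)$.

The boundary of each hole has connected preimage, because its period is $\pm 1$. The outer boundary has period $0$, so it has $m$ preimages. Thus $S$ has $2g+m$ boundary circles and Euler characteristic $m(1-2g)$, and its genus is $(g-1)(m-1)$. In part (b) the genus is positive.

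Fix $z_0 \in S$ and define
$$u(s,z) = \int_{z_0}^z \pi^* \alpha_s \ \in \RR/m\ZZ.$$
By the choice of the covering, $u$ is a well-defined smooth function on $[0,1] \times S$. If $z \ne z'$ and $\pi(z) = \pi(z')$, then $u(s,z) - u(s,z')$ is a non-zero element of $\ZZ/m\ZZ$.

\vskip3pt
{\it Step 3: the embedding.} We think of $D(1)$ as the square $(0,1)^2$, and of $D(m)$ minus its center as the annulus $(0,1) \times \RR/m\ZZ$. Both have coordinates $(s,t)$ and area form $ds \wedge dt$. Define $E : D(1) \times S \to D(m) \times D(b)$ by
$$E(s,t,z) = \big(s, \ t - u(s,z), \ \phi_s(\pi(z))\big).$$
Using (\ref{pull}), we compute
$$E^*(ds \wedge dt + \sigma) = (ds \wedge dt - ds \wedge \pi^*\alpha_s) + (\pi^*\sigma + ds \wedge \pi^*\alpha_s) = ds \wedge dt + \pi^*\sigma.$$
So $E$ is symplectic.

Next we check that $E$ is injective. Suppose that $E(s,t,z) = E(s',t',z')$. Then $s = s'$, and so $\pi(z) = \pi(z')$. Therefore $t-t' = u(s,z)-u(s,z')$ modulo $m$, and the right side lies in $\ZZ/m\ZZ$. Since $|t-t'|<1$, we get $t=t'$. Then $u(s,z) = u(s,z')$, which forces $z=z'$.

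We have embedded $D(1) \times S$ in $D(m) \times D(b)$. As $\delta \to 0$, the area of $S$ tends to $m(b-g)$. Both parts now follow from the consequence of Moser's theorem stated above.
\end{proof}

\section{Consequences of the main lemma}

Besides the main lemma, we need to embed a disk of any area into a punctured torus, with the help of a second factor. The next lemma follows the proof of the main lemma of \cite{Gu}. A linear map wraps the domain around a torus, an idea due to Polterovich, and Guth's map $\Psi$ steers the image away from the puncture. The change is that we use a shear whose slices are fundamental domains for the torus, so that little volume is lost. A similar shear underlies the folding in \cite{H}.

\begin{lemma}\label{shear}
For all $a, h, A > 0$,
$$D(a) \times D(h) \emb \Sigma(A) \times D\left( \frac{ah}{A} \Big(1 + \frac{A}{h}\Big) \right).$$
\end{lemma}

\begin{proof}
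By scaling we may take $A=1$, and we identify $\Sigma(1)$ with $(\RR^2 - \ZZ^2)/\ZZ^2$. It suffices to embed, for each small $\delta>0$, the set
$$U = \{ (x_1,y_1) \in (0,h) \times (0,1-\delta), \ \ (x_2,y_2) \in (0,1) \times (0,a) \}$$
in $\Sigma(1) \times D(a(h+1))$. We first apply the linear symplectomorphism
$$X_1 = x_1, \qquad Y_1 = y_1 - y_2, \qquad X_2 = x_1 + x_2, \qquad Y_2 = y_2.$$
On the image of $U$ we have $|Y_1| < a+1$, and $(X_2,Y_2)$ lies in the rectangle $(0,h+1) \times (0,a)$ of area $a(h+1)$. If two points of the image have the same $(X_2,Y_2)$, then
\begin{equation}\label{slice}
|X_1 - X_1'| < 1 \qquad \text{and} \qquad |Y_1 - Y_1'| < 1-\delta.
\end{equation}

Choose a diffeomorphism $f$ of $\RR$ with $f(0)=0$ and $f(X+1) = f(X)+1$, such that $f' > 1-\delta$ everywhere and $f'(0) > 2(a+1)$. The map
$$\Psi(X,Y) = \Big( f(X), \ \frac12 + \frac{Y}{f'(X)} \Big)$$
preserves area. We apply it to $(X_1,Y_1)$ and reduce the result modulo $\ZZ^2$, leaving $(X_2,Y_2)$ unchanged.

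If $f(X_1)$ is an integer, then so is $X_1$, and the second coordinate of $\Psi(X_1,Y_1)$ lies strictly between $0$ and $1$. So the image misses the puncture.

Now suppose that two points have the same image. They have the same $(X_2,Y_2)$, so (\ref{slice}) applies. Since $f(X_1) - f(X_1')$ is an integer, so is $X_1 - X_1'$, and hence $X_1 = X_1'$. Then $(Y_1 - Y_1')/f'(X_1)$ is an integer of absolute value less than $1$, and hence $Y_1 = Y_1'$. The map is injective.
\end{proof}

We record repeated uses of the main lemma in a tree. A {\it splitting tree} is a finite rooted tree in which each vertex $v$ has a size $c_v>0$, subject to the following rules. The root has size $1$. Each inner vertex $v$ (that is, each vertex which is not a leaf) has exactly two children. Their sizes are $m_v c_v$ and $\rho_v c_v$, where $m_v \ge 2$ is an integer and $\rho_v > 2$ is a real number. We put
$$A_v = m_v(\rho_v - 2)\, c_v \qquad \text{and} \qquad \theta = \prod_v \Big(1 - \frac{2}{\rho_v}\Big),$$
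where $v$ runs over the inner vertices. A tree with $n-1$ leaves has $n-2$ inner vertices. For $n=2$ it consists of the root alone.

\begin{prop}\label{tree}
If the leaves of a splitting tree have sizes $\beta_1, \dots, \beta_{n-1}$, then
$$D(1) \times \prod_v \Sigma(A_v) \emb P(\beta_1, \dots, \beta_{n-1}) \qquad \text{and} \qquad \prod_v A_v = \theta \, \beta_1 \cdots \beta_{n-1}.$$
\end{prop}

\begin{proof}
At each inner vertex, part (b) of the main lemma gives
$$D(c_v) \times \Sigma(A_v) \emb D(m_v c_v) \times D(\rho_v c_v).$$
Also $c_v A_v = (1-2/\rho_v)(m_v c_v)(\rho_v c_v)$. We apply these two relations at the root, then at its children, and so on down to the leaves.
\end{proof}

The next proposition turns a splitting tree into an embedding of polydisks.

\begin{prop}\label{assemble}
Suppose that $a_1 = 1$ and $0 < \eta \le 1/2$. Take a splitting tree whose leaves have sizes $\beta_1, \dots, \beta_{n-1}$. Assume that $\beta_i \le b_i$ for each $i$, and that all the numbers $\beta_i$ and $A_v$ are at most $\eta b_2$. Let $k_i = \lfloor b_i/\beta_i \rfloor$. If
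\begin{equation}\label{cond}
a_2 \cdots a_n \le (1-\eta)^{2n-3} \, \theta \, b_n \prod_{i=1}^{n-1} k_i \beta_i,
\end{equation}
then $P \emb P'$.
\end{prop}

\begin{proof}
We have $b_1 \ge \beta_1 \ge 1$. If $a_n \le b_2$, then $P \subset P'$. So we assume that $a_n > b_2$.

First we move the spare volume of $P'$ into its last factor. Let $T_0 = b_n$. For $1 \le i \le n-1$, let $T_i = k_i(T_{i-1} - \beta_i)$ if $k_i \ge 2$, and let $T_i = T_{i-1}$ if $k_i = 1$. Since $\beta_i \le \eta b_n$ and $\eta \le 1/2$, induction gives $T_i \ge T_{i-1} \ge b_n$ and $T_i \ge (1-\eta) k_i T_{i-1}$. By part (a) of the main lemma, or by inclusion when $k_i=1$,
$$D(\beta_i) \times D(T_i) \emb D(b_i) \times D(T_{i-1}).$$
We write $T = T_{n-1}$. Composing these embeddings and using Proposition \ref{tree}, we get
\begin{equation}\label{target}
D(1) \times \prod_v \Sigma(A_v) \times D(T) \emb P(\beta_1, \dots, \beta_{n-1}) \times D(T) \emb P'.
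\end{equation}
Moreover, $T \ge b_2$ and $T \ge (1-\eta)^{n-1} b_n k_1 \cdots k_{n-1}$.

Next we embed $P(a_2, \dots, a_n)$ in $\prod_v \Sigma(A_v) \times D(T)$. Match the $n-2$ numbers $a_2, \dots, a_{n-1}$ with the $n-2$ numbers $A_v$ in any way. Label the resulting pairs $(\hat a_j, \hat A_j)$ so that the ratios $r_j = (1+\eta)\hat a_j/\hat A_j$ satisfy $r_1 \ge \dots \ge r_{n-2}$. Define
$$h_0 = a_n, \qquad h_j = \max\{ b_2, \ r_j h_{j-1} \}.$$
Every $h_j$ is at least $b_2$, so $\hat A_j/h_{j-1} \le \eta$. Lemma \ref{shear} gives
$$D(\hat a_j) \times D(h_{j-1}) \emb \Sigma(\hat A_j) \times D(h_j).$$
Composing, we get $P(a_2, \dots, a_n) \emb \prod_v \Sigma(A_v) \times D(h_{n-2})$.

It remains to check that $h_{n-2} \le T$. We claim that $h_j = \max\{b_2, \ r_1 \cdots r_j a_n\}$. If $r_1 \cdots r_{j-1} a_n \ge b_2$, the inductive step is immediate. Otherwise one of $r_1, \dots, r_{j-1}$ is less than $1$. Then $r_j<1$, and both sides equal $b_2$. This proves the claim. Finally, by Proposition \ref{tree} and (\ref{cond}),
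$$r_1 \cdots r_{n-2}\, a_n = \frac{(1+\eta)^{n-2}\, a_2 \cdots a_n}{\theta \, \beta_1 \cdots \beta_{n-1}} \le (1-\eta)^{n-1} b_n k_1 \cdots k_{n-1} \le T.$$
So $h_{n-2} \le T$. We take the product with $D(1)$ and compose with (\ref{target}).
\end{proof}

Theorems \ref{t1} and \ref{t2} come from different choices of the tree. For the first we take $\rho_v$ large, to save volume. For the second we take $\rho_v$ close to $2$, to keep the leaves small. In both proofs we scale so that $a_1=1$. We use the fact that for each $\ell \ge 1$ there is a binary tree with $\ell$ leaves and depth $\lceil \log_2 \ell \rceil$.

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\eta = \epsilon/(4n)$ and $\rho = 2/\eta = 8n/\epsilon$. The hypothesis on $b_2$ says that
\begin{equation}\label{room}
\eta b_2 \ge 2\rho^2 \min\{2^n, \ \rho^{\log_2 n}\}.
\end{equation}
If $n=2$, we apply Proposition \ref{assemble} to the tree with one vertex. It gives the embedding whenever $a_2 \le (1-\eta) \lfloor b_1 \rfloor b_2$, which is enough. From now on $n \ge 3$.

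Let $\beta_1 = \lfloor b_1 \rfloor$ if $b_1 \le \rho$, and let $\beta_1 = 2$ otherwise. In both cases $\beta_1$ is an integer with $2 \le \beta_1 \le \min\{b_1,\rho\}$, and
$$k_1 \beta_1 \ge (1-\eta) \lfloor b_1 \rfloor.$$
We give the root two children. One is a leaf of size $\beta_1$. The other has size $\rho$ and is the top of a subtree with $n-2$ leaves. At each inner vertex of this subtree we take $m_v = 2$ and $\rho_v = \rho$. Then $\theta = (1-\eta)^{n-2}$, and the number $A_v$ at the root is at most $\rho^2$.

We consider two shapes for the subtree. The first has depth $d = \lceil \log_2(n-2) \rceil \le 1 + \log_2 n$. Its leaves have size at most $\rho^{d+1}$, and its inner vertices have size at most $\rho^d$. So its numbers $\beta_i$ and $A_v$ are at most $2\rho^{d+1} \le 2\rho^2 \rho^{\log_2 n}$. In the second shape, the child of size $\rho c_v$ of each inner vertex $v$ is a leaf. Then the inner vertices have size at most $2^{n-4}\rho$, so the numbers $\beta_i$ and $A_v$ are at most $2^n \rho^2$. By (\ref{room}), one of the two shapes makes all the $\beta_i$ and $A_v$ at most $\eta b_2$.

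For $2 \le i \le n-1$ we then have $\beta_i \le \eta b_i$, and so $k_i \beta_i \ge b_i - \beta_i \ge (1-\eta) b_i$. Hence the right side of (\ref{cond}) is at least
$$(1-\eta)^{4n-6} \lfloor b_1 \rfloor \, b_2 \cdots b_n \ge (1-\epsilon) \lfloor b_1 \rfloor \, b_2 \cdots b_n,$$
and Proposition \ref{assemble} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We apply Proposition \ref{assemble} with $\eta = 1/2$. If $n = 2$, we use the tree with one vertex. Suppose that $n \ge 3$, and take a tree with $n-1$ leaves and depth $d = \lceil \log_2(n-1) \rceil$. Note that $2^d \le 2(n-2)$. At an inner vertex of depth $d-j$, where $1 \le j \le d$, we take
$$m_v = 2, \qquad \rho_v = 2(1+2^{-j}).$$
Every vertex has size at most $2^d \prod_{j \ge 1} (1+2^{-j}) < e\, 2^d < 6n$. Also $A_v \le 2c_v$, which is the size of a child of $v$. Since $b_1 \ge 12n$, all the numbers $\beta_i$ and $A_v$ are at most $b_1/2$.

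There are at most $2^{d-j}$ vertices of depth $d-j$, and at each inner one
$$1 - \frac{2}{\rho_v} = \frac{1}{2^j+1} \ge \frac23 \cdot 2^{-j}.$$
Using $\sum_{j \ge 1} 2^{-j} = 1$ and $\sum_{j \ge 1} j2^{-j} = 2$, we get $\theta \ge 6^{-2^d} \ge 36^{-(n-2)}$. The last bound also holds for $n=2$, where $\theta=1$. Since $k_i\beta_i \ge b_i/2$, the right side of (\ref{cond}) is at least
$$2^{-(2n-3)} \cdot 36^{-(n-2)} \cdot 2^{-(n-1)} \, b_1 \cdots b_n = \frac{b_1 \cdots b_n}{4 \cdot 288^{n-2}}.$$
This proves the first statement. The second follows once we know that $4 \cdot 288^{n-2} \le (12n)^n$. That inequality is equivalent to $(24/n)^n \le 144^2$, and $(24/n)^n \le e^{24/e} < 7000$ for every $n$.
\end{proof}

We finish the section with the two corollaries.

\begin{proof}[Proof of Corollary \ref{c1}]
We have $b_2/a_1 \ge b_1/a_1 \ge K(n,\epsilon/2) \ge 2/\epsilon$. Hence $a_1 \lfloor b_1/a_1 \rfloor \ge (1-\epsilon/2)\, b_1$. Since $(1-\epsilon/2)^2 \ge 1-\epsilon$, we can apply Theorem \ref{t1} with $\epsilon/2$ in place of $\epsilon$.
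\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Schlenk proved that the fraction of the volume of $M$ which can be filled by a symplectically embedded, rescaled copy of $P(1,\dots,1,a)$ tends to $1$ as $a \to \infty$ \cite[Chapter 6]{S}. So we can fix a polydisk $P'$ which embeds in $M$ and has $\operatorname{vol} P' \ge (1-\epsilon/3) \operatorname{vol} M$. Let $\delta = b_1/(2K(n,\epsilon/6))$.

Suppose that $a_1 \le \delta$ and $\operatorname{vol} P \le (1-\epsilon) \operatorname{vol} M$. A slightly enlarged copy of $P$ has smallest factor at most $2\delta$ and volume at most $(1-\epsilon/3) \operatorname{vol} P'$. We apply Corollary \ref{c1} to this copy, with $\epsilon/3$ in place of $\epsilon$. It follows that $P$ embeds in $P'$, and hence in $M$.
\end{proof}

\section{Appendix: An obstruction in dimension four}

Here we prove Theorem \ref{t3}. If $a \le 2b-2$, the embedding is part (a) of the main lemma with $c=1$ and $m=2$. For the converse we recall the part of Hutchings' criterion that we need.

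A {\it convex generator} $\Lambda$ is a path with lattice vertices from $(0,y(\Lambda))$ to $(x(\Lambda),0)$. It is the graph of a non-increasing concave piecewise linear function, possibly followed by a vertical segment. Each edge is labelled $e$ or $h$, and horizontal and vertical edges are labelled $e$. Let $h(\Lambda)$ be the number of edges labelled $h$. Let $m(\Lambda)+1$ be the number of lattice points on the path, and let $L(\Lambda)$ be the number of lattice points in the closed region bounded by the path and the axes. The {\it index} of $\Lambda$ is
$$I(\Lambda) = 2(L(\Lambda)-1) - h(\Lambda).$$
Products of generators are formed by arranging their edges in order of slope. In particular, $x$ and $y$ are additive under products.

For the closed polydisk $X$ with factors of areas $p$ and $q$, the {\it action} of $\Lambda$ is $\mathcal{A}_X(\Lambda) = p\, x(\Lambda) + q\, y(\Lambda)$. A generator is {\it minimal} for $X$ if all its edges are labelled $e$, and every other such generator with the same index has strictly larger action.

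\begin{reftheorem}[Hutchings {\cite[Theorem 1.19]{Hu}}]
Suppose that a closed four-dimensional polydisk $X$ symplectically embeds in another one, $X'$. Let $\Lambda'$ be minimal for $X'$. Then there is a convex generator $\Lambda$ with $I(\Lambda) = I(\Lambda')$, and there are factorizations $\Lambda = \Lambda_1 \cdots \Lambda_k$ and $\Lambda' = \Lambda'_1 \cdots \Lambda'_k$, such that for each $i$ we have $\mathcal{A}_X(\Lambda_i) \le \mathcal{A}_{X'}(\Lambda_i')$ and
$$x(\Lambda_i) + y(\Lambda_i) - h(\Lambda_i)/2 \ge x(\Lambda_i') + y(\Lambda_i') + m(\Lambda_i') - 1.$$
\end{reftheorem}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that $P(1,a) \emb P(2,b)$ with $b \ge 2$ and $a > 2b-2$. After increasing $b$ slightly, we may assume that $2b$ is not an integer. Let $J$ be the integer with
$$2b-1 < J < 2b.$$
Let $X'$ be the closure of $P(2,b)$. Let $\Lambda'$ be the path from $(0,2)$ to $(J-1,2)$ to $(J-1,0)$, so that $L(\Lambda') = 3J$.

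We check that $\Lambda'$ is minimal for $X'$. Let $\Gamma \ne \Lambda'$ have the same index and all edges labelled $e$. Put $N = x(\Gamma)+1$ and $Y = y(\Gamma)+1$, so that $NY \ge L(\Gamma) = 3J$. Then
$$\mathcal{A}_{X'}(\Gamma) - \mathcal{A}_{X'}(\Lambda') = 2N + bY - 2J - 3b \ge \frac{(Y-3)(bY-2J)}{Y}.$$
Since $b < J < 2b$, the right side is positive for $Y \le 2$ and for $Y \ge 4$. If $Y=3$, then $N>J$, because $N=J$ would force $\Gamma = \Lambda'$. So the difference is positive in this case too.

For every $\lambda<1$, the closure of $P(\lambda, \lambda a)$ embeds in $X'$, and we apply Hutchings' theorem. Write $x_i, y_i$ and $x_i', y_i'$ for the values of $x$ and $y$ on $\Lambda_i$ and $\Lambda_i'$. The edges of $\Lambda_i'$ are horizontal or vertical, so $m(\Lambda_i') = x_i'+y_i'$. We get
$$\lambda(x_i + a y_i) \le 2x_i' + b y_i' \qquad \text{and} \qquad x_i + y_i \ge 2x_i' + 2y_i' - 1.$$
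For $\lambda \ge 1/2$, only finitely many quadruples $(x_i,y_i,x_i',y_i')$ can occur. Hence, if we choose $\lambda$ close enough to $1$, the first inequality holds with $\lambda$ replaced by $1$. Subtracting the second inequality and using $y_i' \le 2$, we find
$$(a-1)\, y_i \le (b-2)\, y_i' + 1 \le 2b-3 < a-1.$$
So every $y_i$ is zero, and $\Lambda$ is a horizontal segment. Since $I(\Lambda) = I(\Lambda')$, its length is $3J-1$. Summing the action inequalities gives
$$3J - 1 \le 2(J-1) + 2b.$$
This says that $J \le 2b-1$, contrary to the choice of $J$.
\end{proof}

\end{document}
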